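# A (7/4 + ε)-approximation for k-MST and a (3/2 + ε)-approximation for prize-collecting Steiner tree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a connected undirected graph with nonnegative rational edge costs $c$ and a root $r$. We study two problems.

- **Quota tree.** Given nonnegative integer vertex weights $b$ and an integer $k$, find a cheapest tree that contains $r$ and has weight at least $k$. The case $b\equiv1$ is **$k$-MST**.
- **Prize-collecting Steiner tree (PCST).** Given prizes $\pi\ge0$, find a tree $T\ni r$ minimizing $c(T)+\pi(V\setminus V(T))$.

The unrooted versions reduce to these by trying every root.

**Previous results.** The best known ratio for $k$-MST is 2, proved by Garg in 2005 [9], after a ratio of $2+\varepsilon$ by Arora and Karakostas [3]. It is still the bound quoted in late 2026 [14].

For PCST, Goemans and Williamson [11] obtained ratio 2. Archer et al. [2] improved this to 1.9672, and Ahmadi et al. [1] to 1.7994, the best known ratio. A guarantee that loses nothing on the prizes is called *Lagrangian multiplier preserving* (LMP). To my knowledge, the best LMP factor is still the 2 of [11].

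**New results.** We improve all three bounds. For every fixed $\varepsilon>0$, the following algorithms are deterministic and run in polynomial time, with an exponent that depends heavily on $\varepsilon$.

**Theorem 1.** There is a $(7/4+\varepsilon)$-approximation algorithm for quota tree, and hence for $k$-MST.

**Theorem 2.** There is an algorithm for PCST whose output $T$ satisfies, for every tree $T^*\ni r$,
$$c(T)+\pi(V\setminus V(T))\le(3/2+\varepsilon)\,c(T^*)+\pi(V\setminus V(T^*)).$$

**Method and credit.** Our starting point is Grandoni's work on min-power Steiner tree [12]. He decomposes a tree into components of constant size and applies the iterative randomized rounding of Byrka, Grandoni, Rothvoß and Sanità [4]. A cost is paid until the last of several witnesses is deleted, and two witnesses give the factor $H_2=3/2$.

Here the two witnesses of an edge are its two traversals in an Euler tour. Section 3 proves a deletion lemma for walks that needs no fixed terminal set. We track deletions with a harmonic potential, as in [10, 13].

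With prizes, components of constant size suffice only within one length scale. Sections 4–6 therefore remove the scales one at a time. They use shortcut edges that carry prizes, related in spirit to the shortcutting in [6].

Section 7 applies the rounding a second time to meet the quota. It also uses Lagrangian bisection [5, 8] and the guessing of a net of the optimal tree [3].

## 2. Witnesses and the main technical theorem

An *instance* is $I=(V,d,\pi,r)$, where $d$ is a metric with zero distances allowed, $\pi\ge0$, and $n=|V|$. For a multigraph $\Gamma$ on a subset of $V$, let $\kappa(\Gamma)$ be its number of components, and let
$$\operatorname{net}(\Gamma)=\pi(V(\Gamma))-(\text{total edge length of }\Gamma).$$
A *solution* is a connected graph containing $r$. It can always be replaced by a spanning tree. We pass freely between a graph and its shortest-path metric.

Write $\operatorname{st}(U)$ for the minimum length of a tree containing $U$. Such a tree can be computed in polynomial time when $|U|$ is bounded [7].

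A *witness* $W$ for $I$ is a tree with root $o$ and edge lengths $\ell\ge0$, together with:

- a map $\varphi:V(W)\to V$ with $\varphi(o)=r$ and $d(\varphi x,\varphi y)\le\ell(xy)$ for every edge $xy$;
- node prizes $\rho\ge0$ with $\rho(\varphi^{-1}(v))\le\pi(v)$ for every $v\in V$;
- a possibly empty family of edge-disjoint paths starting at $o$, called *spines*.

Put $w(e)=\ell(e)$ on spines and $w(e)=\frac32\ell(e)$ elsewhere. Nodes with $\rho>0$ are *tokens*, and $N(W)$ is their number.

**Theorem 3.** Fix $\eta>0$. Given an instance and $\omega>0$, one can compute in polynomial time a solution $T$ such that
$$\operatorname{net}(T)\ge\rho(W)-w(W)-\eta\omega$$
for every witness $W$ with $w(W)\le\omega$.

*Proof of Theorem 2 from Theorem 3.* Take $W=T^*$ with no spines, and $\eta=\varepsilon/3$. Try polynomially many powers of two for $\omega$, so that one lies in $[\frac32c(T^*),3c(T^*)]$ whenever $c(T^*)>0$. Also try the tree of all vertices at distance zero from $r$. Return the best result. ∎

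We will twice use the following standard fact.

**Lemma 4.** For $\theta>0$, the nodes of a tree of length $L$ can be covered by at most $1+3L/\theta$ edge-disjoint subtrees, each of length at most $\theta$.

*Proof.* Delete the edges longer than $\theta/3$. While a component is longer than $\theta$, root it and take a deepest node whose descendant subtree has length at least $\theta/3$. Each branch below that node is shorter than $2\theta/3$. So some of these branches have total length in $[\theta/3,\theta]$, and we split them off. Each deletion or split adds one subtree and uses up length at least $\theta/3$. ∎

## 3. Iterative randomized rounding for walks

This section applies to any graph with nonnegative edge lengths $c$. A *system over $Y$* is a finite collection $K$ of walks, each starting in $Y$. If $K$ traverses edge $e$ exactly $m_e$ times, put
$$c(K)=\sum_{e:\,m_e\ge1}c(e),\qquad \Phi(K)=\sum_e c(e)H_{m_e},\qquad H_m=\sum_{i=1}^m\frac1i .$$

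**Lemma 5 (deletion).** Let $K$ be a system over $Y$. Let $Z$ be a random vertex set with $\Pr[v\in Z]\le p\le1$ for every $v$. Using additional randomness, one can delete steps of $K$ so that:

1. every step is deleted with probability exactly $p$;
2. every step ending in $Z$ is deleted;
3. the surviving steps form a system $K'$ over $Y\cup Z$.

Moreover, $\mathbb E\,\Phi(K')\le\Phi(K)-p\,c(K)$.

*Proof.* Consider a walk $v_0,\dots,v_m$, and let $D_{m+1}$ be the sure event. For $i=m,\dots,1$, choose an event $D_i$ of probability $p$ with
$$\{v_i\in Z\}\subseteq D_i\subseteq\{v_i\in Z\}\cup D_{i+1}.$$
This is possible because the left event has probability at most $p$ and the right event has probability at least $p$. Delete the step into $v_i$ when $D_i$ occurs. If that step is deleted and the next one survives, then $v_i\in Z$. This proves 1–3.

Deleting $j$ of the $m$ traversals of $e$ lowers $\Phi$ by at least $c(e)j/m$, and $\mathbb E\,j=pm$. ∎

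**Lemma 6.** For fixed $t$, one can compute in polynomial time a solution $T$ such that, for every family of walks $K_i$ from $r$ with at most $t$ steps each,
$$\operatorname{net}(T)\ge\pi\Big(\{r\}\cup\bigcup_iV(K_i)\Big)-\sum_i\Phi(K_i).$$

*Proof.* Let $Y\ni r$. A *column* is a pair $(K,Z)$, where $K$ is a system over $Y$ with at most $t$ steps in total and $\emptyset\ne Z\subseteq V(K)\setminus Y$. Walks with no steps are omitted, so there are polynomially many columns. Define
$$\mathrm{LP}(Y)=\max\Big\{\sum x_{K,Z}\big(\pi(Z)-\Phi(K)\big):\ x\ge0,\ \sum_{(K,Z):\,v\in Z}x_{K,Z}\le1\ \ \forall v\Big\}.$$
We claim that if $\mathrm{LP}(Y)>0$, then some column satisfies
$$\pi(V(K)\setminus Y)-c(K)+\mathrm{LP}(Y\cup V(K))\ge \mathrm{LP}(Y).\tag{1}$$

Let $x$ be optimal and put $p=1/\max(1,\sum x)$. Draw $(K,Z)$ with probability $p\,x_{K,Z}$. With the remaining probability, let $K$ and $Z$ be empty. Then $\Pr[v\in Z]\le p$ for all $v$.

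Apply Lemma 5 to every column $(J,U)$, obtaining $J'$. For each $v\in U$, fix in advance a step of $J$ ending at $v$, and keep $v$ in $U'$ exactly when that step survives. Then $U'\cap Z=\emptyset$ and $\mathbb E\,\pi(U')=(1-p)\pi(U)$.

Give $(J',U')$ the value $x_{J,U}$, remove $V(K)$ from every $U'$, and discard pairs whose set becomes empty. This is feasible for $\mathrm{LP}(Y\cup V(K))$. The removal loses at most $\pi(V(K)\setminus(Y\cup Z))$. So the left side of (1) is at least
$$\pi(Z)-c(K)+\sum x_{J,U}\big(\pi(U')-\Phi(J')\big).$$
Its expectation is at least
$$\sum x_{J,U}\Big(p\pi(U)-p\,c(J)+(1-p)\pi(U)-\Phi(J)+p\,c(J)\Big)=\mathrm{LP}(Y).$$
The empty draw gives equality in (1), so some column satisfies (1).

Start with $Y=\{r\}$. While $\mathrm{LP}(Y)>0$, find such a column by enumeration, buy its edges, and add its vertices to $Y$. This stops within $n$ iterations. Summing (1) gives $\operatorname{net}(T)\ge\pi(r)+\mathrm{LP}(\{r\})$.

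Finally, the walks $K_i$ give a feasible LP solution: assign each visited vertex other than $r$ to one walk that visits it. ∎

## 4. Removing one scale: the algorithm

Fix an integer $h\ge378$. Then fix an integer $M$ so large that
$$M\ge16+16\log_2(q+2),\qquad\text{where }\mu=M^h\text{ and }q=h\mu^2 .$$
Given an instance $I$ and a number $B$ with $0<B\le\pi(r)$, we build a new instance $I^+$ in three steps.

### Step 1: virtual edges

Let $x,y\in V$ and $U\subseteq V$ with $|U|\le q$. A *colouring* labels each vertex of $U$ red, blue or free. Its *price* is the minimum of
$$\operatorname{st}(U'\cup\{u,u'\})-\pi(U'),$$
where $u$ is $x$ or a red vertex, $u'$ is $y$ or a blue vertex, and $U'$ is a set of free vertices.

For each $(x,y,U)$, create a *virtual edge* $xy$. Its length is the maximum of zero and the prices of all colourings. Let $d'$ be the shortest-path metric of the virtual edges. Taking $U=\emptyset$ shows $d'\le d$.

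Many virtual edges may rely on the same prize. The next lemma shows that this is harmless.

**Lemma 7 (lifting).** A graph $\Gamma$ with ordinary and virtual edges can be converted in polynomial time into a graph with only ordinary edges, without losing vertices, increasing $\kappa$, or decreasing $\operatorname{net}$.

*Proof.* Take a virtual edge $e$ given by $(x,y,U)$. If it is not a bridge, delete it.

Otherwise, colour a vertex of $U$ red if it lies in the component of $x$ in $\Gamma-e$, blue if it lies elsewhere in $\Gamma$, and free if it lies outside $\Gamma$. Replace $e$ by a tree attaining the price of this colouring. That tree joins two different components of $\Gamma-e$ and collects the new prizes $\pi(U')$. Its length minus $\pi(U')$ is at most the length of $e$. Repeat for the remaining virtual edges. ∎

### Step 2: clusters

We run a local search over graphs $\Gamma\ni r$ with ordinary edges, maximizing
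$$\operatorname{val}(\Gamma)=\operatorname{net}(\Gamma)-B(\kappa(\Gamma)-1).$$
There are two moves.

- **Link.** If vertices in different components have $d'$-distance at most $B/2$, add a shortest virtual path between them and apply Lemma 7. This gains at least $B/2$.
- **Rebuild $C$**, where $C$ is a component or is empty. Let $\pi_C$ be $\pi$ with the prizes on all other components set to zero. Add an *opening edge* of length $B$ from $r$ to every vertex. Run Lemma 6 with prizes $\pi_C$ and $t=4q+1$. Delete the opening edges from its output to get $\Delta_C$, and replace $\Gamma$ by $(\Gamma-C)\cup\Delta_C$.

Start with all vertices isolated, and apply moves as long as one gains at least $B/2$. The initial value is $\pi(V)-(n-1)B$ and no value exceeds $\pi(V)$. So there are at most $2n$ moves. The final components are the *clusters*.

Define
$$\beta_C=\pi_C(V(\Delta_C))-d(\Delta_C)-B(\kappa(\Delta_C)-1).$$
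This is at least the guarantee of Lemma 6, and in particular $\beta_C\ge\pi_C(r)\ge0$.

Rebuilding leaves at most $\kappa(\Gamma)+\kappa(\Delta_C)-1$ components, so it gains at least $\beta_C-\operatorname{net}(C)$. If $C$ is a component not containing $r$, the bound on components drops by one, and the bound on the gain rises by $B$. With $\operatorname{net}(\emptyset)=0$, the following therefore hold at termination.

- **(P1)** Different clusters are at $d'$-distance greater than $B/2$.
- **(P2)** $\beta_C<\operatorname{net}(C)+B/2$ for every cluster $C$ and for $C=\emptyset$.
- **(P3)** Every cluster has $\operatorname{net}(C)\ge0$. The cluster of $r$ has $\operatorname{net}(C)\ge\pi(r)-B/2$.

### Step 3: the new instance

Choose a representative in each cluster $C$, using $r$ in its own cluster. Give the representative the prize $\pi^+=\operatorname{net}(C)$, and give all other vertices prize zero. Obtain $d^+$ from $d'$ by adding zero-length edges between vertices of the same cluster and taking shortest paths. Set $I^+=(V,d^+,\pi^+,r)$.

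**Every solution of $I^+$ lifts to a solution of $I$ with at least the same net value.** Expand its edges into virtual edges and zero-length cluster edges. Add every cluster that the resulting graph meets, and delete the zero-length cluster edges. The graph stays connected, and by (P3) its net value does not decrease. Now apply Lemma 7.

## 5. Removing one scale: the analysis

For a witness $W$ and $\theta>0$, define
$$\Lambda_W(\theta)=\min_F\big\{w(F)+\theta\,\kappa(F)+\rho(W\setminus F)\big\}.$$
Here $F$ ranges over subforests of $W$, possibly empty or with isolated nodes, and $\rho(W\setminus F)$ is the prize of the nodes outside $F$. The function $\Lambda_W$ is nondecreasing, and $0\le\Lambda_W(\theta)\le w(W)+\theta$.

The next lemma says that the witness loses prize and weight in nearly equal amounts. Parts (c)–(e) will let us sum the errors over all scales.

**Lemma 8.** Let $a>0$ and $A=\mu a\le\pi(r)$. Let $W$ be a witness for $I$, and put
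$$\mathrm{err}=27\Big(\frac{\Lambda_W(A)}h+A\Big(1+\frac{2N(W)}q\Big)\Big).$$
There exist $B\in\{aM,\dots,aM^h\}$, a witness $W^+$ for the resulting instance $I^+$, and $\delta\ge0$ such that:

- (a) $\rho(W^+)\ge\rho(W)-\delta-\mathrm{err}$;
- (b) $w(W^+)\le w(W)-\delta+\mathrm{err}$;
- (c) $\Lambda_W(a)\le\delta+\mathrm{err}$;
- (d) $\Lambda_W(A)\le\Lambda_{W^+}(A)+2\delta+\mathrm{err}$;
- (e) $aN(W^+)\le\mathrm{err}$.

The proof occupies the rest of this section. Write $\Lambda=\Lambda_W$.

### 5.1 Preparation

By inserting zero-length edges, assume that all tokens are leaves other than $o$, and that every node other than $o$ has at most two children. This changes none of $\rho(W)$, $w(W)$, $N(W)$ or $\Lambda$.

By telescoping, there is $i\in\{1,\dots,h\}$ such that $\sigma=aM^{i-1}$ and $B=aM^i$ satisfy
$$\Lambda(B)-\Lambda(\sigma)\le\Lambda(A)/h.$$
Put $\tau=\sigma(2+2\log_2(q+2))$. By the choice of $M$, we have $\tau\le B/8$.

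Working bottom-up, declare the parent edge of a node *cut* when more than $q/2$ tokens are connected to that node from below by uncut edges. There are $f\le2N(W)/q$ cut edges. After the cut edges and $o$ are removed, each component contains at most $q$ tokens. Put
$$\gamma=\Lambda(B)-\Lambda(\sigma)+(f+1)B .$$
Then $27\gamma\le\mathrm{err}$.

### 5.2 Paying for edges with prizes

Send credit up the tree as follows.

A node receives its own prize and the credit arriving from its children. It keeps at most $\sigma$, and any excess *overflows* and is lost. If the node has an uncut parent edge $e$, it spends as much as possible on $e$, up to $w(e)$. Call this payment $\delta(e)$. The remainder passes to the parent. If the node has no uncut parent edge, its credit is *discarded*.

Cut edges have $\delta(e)=0$. Let $\delta$ be the total payment. Define reduced weights $w^-(e)=w(e)-\delta(e)$. Let $\ell^-=w^-$ on spines and $\ell^-=\frac23w^-$ elsewhere. Thus $\ell(e)\le\ell^-(e)+\delta(e)$.

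Call an edge *open* if positive credit passes through it to the parent. Open edges are fully paid, so they have $\ell^-=0$.

**Claim A.** $\Lambda(B)\le\delta+\gamma$.

*Proof.* Let $F_0$ consist of the overflowing nodes and all upward paths of open edges ending at such nodes. Its edges are fully paid. No credit enters $F_0$ through another edge, and no node outside $F_0$ overflows. The top node of each component of $F_0$ overflows, so it keeps exactly $\sigma$.

Hence the credit $\sigma\kappa(F_0)+\rho(W\setminus F_0)$ is entirely spent on edges outside $F_0$ or discarded. At most $(f+1)\sigma$ is discarded. Therefore
$$\delta+(f+1)\sigma\ge w(F_0)+\sigma\kappa(F_0)+\rho(W\setminus F_0)\ge\Lambda(\sigma).$$
The claim follows from the definition of $\gamma$. ∎

**Claim B.** Let $P$ be the path from a node $x$ to an ancestor $y$. If $P$ has $j$ cut edges, then
$$d'(\varphi x,\varphi y)\le\ell^-(P)+(j+1)\tau .$$

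*Proof.* Since $d'\le d$ and $\ell^-=\ell$ on cut edges, it suffices to treat $j=0$ and $x\ne y$.

Let $Q$ be the union of $P$ and all upward paths of open edges ending in $P-y$. It contains at most $q$ tokens. Let $U$ be their image under $\varphi$. We bound the price of an arbitrary colouring for the virtual edge $(\varphi x,\varphi y,U)$.

Give each token of $Q$ the colour of its image, leaving it uncoloured if the image is free. Colour the leaf $y$ blue. Subdivide the first edge of $P$ at distance zero from $x$, and attach a red leaf to the new node by a zero-length edge. Map both new nodes to $\varphi x$. The tree $Q$ now has maximum degree at most three, and at most $q+2$ coloured leaves.

Take the subtree spanning the coloured leaves and suppress its nodes of degree two. Every node of this tree is within $\log_2(q+2)$ edges of a leaf. Label each node with the colour of a nearest leaf. Some edge has differently labelled ends. So there is a path from a red leaf to a blue leaf with at most $2\log_2(q+2)$ internal nodes.

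Consider this path in $Q$. Delete the first edge of each side branch that contains a coloured leaf. At most $2\log_2(q+2)$ edges are deleted. Let $S$ be the component containing the path, and let $U'$ be the image of its uncoloured tokens.

Every open edge entering $S-y$ from below belongs to $Q$. So the payments on $S$ have only three sources:

- its uncoloured tokens, which contribute at most $\pi(U')$;
- its two coloured leaves, which contribute at most $\sigma$ each;
- the deleted edges, which contribute at most $\sigma$ each.

Thus $\delta(S)\le\pi(U')+\tau$. Edges of $S$ outside $P$ have $\ell^-=0$, so
$$\ell(S)-\pi(U')\le\ell^-(P)+\tau .$$
The image of $S$ is connected and contains $U'$ and the images of the two coloured leaves. So the price of the colouring is at most $\ell^-(P)+\tau$. ∎

### 5.3 The clusters capture the remaining prize

Let $F$ attain $\Lambda(B)$. The prize of a component of $F$ is spent on its edges, is lost by overflow or discarding, or leaves through its top node. At most $\sigma$ leaves through the top node, and the total credit lost in $W$ is $\rho(W)-\delta$. Hence
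$$\rho(F)\le\delta(F)+\rho(W)-\delta+\sigma\kappa(F).$$
Substituting the definition of $\Lambda(B)$ and using Claim A gives
$$w^-(F)+(B-\sigma)\kappa(F)\le\Lambda(B)-\delta\le\gamma .\tag{2}$$

Remove the cut edges from $F$. Apply Lemma 4 to each component, with lengths $\ell^-$ and $\theta=B/4$. Call the resulting subtrees *parts*. Their number $\nu$ is at most $\kappa(F)+f+12\ell^-(F)/B$. By (2), $\ell^-\le w^-$ and $\sigma\le B/2$,
$$B\nu\le Bf+12\gamma\le13\gamma.\tag{3}$$

By Claim B, the image of a part has $d'$-diameter at most $B/4+2\tau\le B/2$. By (P1), **it meets at most one cluster**.

Assign each token of $F$ to one part containing it. Let $\rho_R$ be the prize assigned to part $R$, and put
$$s_R=\max\{0,\ \rho_R-w(R)-2B\}.$$

**Claim C.** A part whose image meets no cluster has $s_R=0$. The parts whose images meet a cluster $C$ satisfy $\sum s_R\le\operatorname{net}(C)$.

*Proof.* Treat the first statement as the case $C=\emptyset$. Let $\mathcal R$ be the set of relevant parts with $s_R>0$. By (P3) we may assume $\mathcal R\neq\emptyset$. The images of these parts avoid all other clusters, so $\pi_C=\pi$ on them.

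Suppose $R\in\mathcal R$ does not contain $o$. It has at most $q$ tokens. Its spine edges, if any, form a path starting at its top node. Keep only the subtree spanning the top node and the tokens. Suppress nodes of degree two, except the top node and the end of the spine. At most $2q$ edges remain.

A depth-first traversal from the top uses spine edges once and other edges twice. Map it by $\varphi$ and prepend an opening edge. This gives a walk from $r$ with at most $4q+1$ steps. Since $H_2=3/2$ and $H_m$ is subadditive in $m$, the walk has $\Phi\le w(R)+B$.

If $R$ contains $o$, treat each branch at $o$ in the same way, with no opening edge.

Lemma 6 now gives
$$\beta_C\ge\sum_{R\in\mathcal R}(\rho_R-w(R)-B)\ge B+\sum_{R\in\mathcal R}s_R .$$
By (P2), $\sum_{\mathcal R}s_R<\operatorname{net}(C)$. For $C=\emptyset$ this is a contradiction, as required. ∎

### 5.4 The new witness

Erase all prizes of $W$. For each part with $s_R>0$, choose $x_R\in R$ whose image lies in a cluster. Attach to $x_R$ a new leaf by a zero-length edge. Give the leaf prize $s_R$ and map it to that cluster's representative.

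Keep the subtree spanning $o$ and the new leaves. Suppress its nodes of degree two, except $o$ and the ends of the remaining spines. The result $W^+$ has at most $3\nu$ edges.

Each edge of $W^+$ represents an ancestor–descendant path $P$ that is entirely on a spine or uses no spine edge. Give it the same type, and length $\ell^-(P)+(j+1)\tau$, where $j$ counts the cut edges of $P$. By Claims B and C, $W^+$ is a witness for $I^+$.

**(a)** By Claim A and (3),
$$\rho(W^+)\ge\rho(F)-w(F)-2B\nu\ge\rho(W)-\Lambda(B)-26\gamma\ge\rho(W)-\delta-27\gamma.$$

**(b)** We have $w(W^+)\le w(W)-\delta+\frac32\tau(f+3\nu)\le w(W)-\delta+8\gamma$.

**(c)** We have $\Lambda(a)\le\Lambda(B)\le\delta+\gamma$.

**(d)** Let $F^+$ attain $\Lambda_{W^+}(A)$. Expand its edges into paths of $W$, identifying each new leaf with its node $x_R$. This adds at most $\delta$ to its weight. Then add every part whose new leaf lies in $F^+$. Neither operation increases the number of components.

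For every other part, $\rho_R\le s_R+w(R)+2B$, and $s_R$ is prize that $F^+$ does not cover. Therefore
$$\Lambda(A)\le\Lambda_{W^+}(A)+\delta+w(F)+\rho(W\setminus F)+2B\nu\le\Lambda_{W^+}(A)+2\delta+27\gamma .$$

**(e)** We have $aN(W^+)\le B\nu\le13\gamma$.

This proves Lemma 8. ∎

## 6. Proof of Theorem 3

Take $h\ge\max(378,864/\eta)$. Let $J$ be the least positive integer with $\mu^{J-1}\ge n$, and put $a_j=\mu^{j-J}\omega/h$ for $0\le j\le J$.

Add $\omega$ to both $\pi(r)$ and $\rho(o)$. This shifts both sides of the desired inequality equally. By (P3), the root prize then stays at least $\omega-a_J\ge a_J$ throughout the algorithm.

**Algorithm.** For every sequence $(B_0,\dots,B_{J-1})$ with $B_j\in\{a_jM,\dots,a_jM^h\}$, do the following.

1. Apply Section 4 with $B_0,\dots,B_{J-1}$ in turn.
2. In the last instance, try every set of at most $432\mu$ vertices, joined to $r$ by a minimum Steiner tree.
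3. Lift the best of these trees to the original instance, taking a spanning tree after each lift.

Return the best solution found.

There are $h^J=n^{O(1)}$ sequences. All distances and prizes are integer combinations of the initial ones, and neither distances nor the total prize increase. So the running time is polynomial.

**Analysis.** Let $W_0=W$. By moving the prize of $\varphi^{-1}(v)$ to a single node for each $v$, assume $N(W_0)\le n$. Lemma 8 gives a sequence $(B_j)$, witnesses $W_1,\dots,W_J$, payments $\delta_j$, and errors
$$e_j=27\Big(\frac{L_j}h+a_{j+1}\Big(1+\frac{2N(W_j)}q\Big)\Big),\qquad L_j=\Lambda_{W_j}(a_{j+1}).$$
Let $E=\sum_{j<J}e_j$ and $D=\sum_{j<J}\delta_j$. Part (b) gives $D+w(W_J)\le\omega+E$.

Apply (d) at level $j$ and (c) at level $j+1$. At the last level, use $\Lambda_{W_J}(a_J)\le w(W_J)+a_J$ in place of (c). This gives
$$\sum_{j<J}L_j\le3D+2E+w(W_J)+a_J\le4\omega+5E .$$

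For $j\ge1$, part (e) gives $a_{j+1}N(W_j)/q=a_{j-1}N(W_j)/h\le e_{j-1}/h$. Also $a_1N(W_0)\le a_J$ and $\sum_j a_{j+1}\le2a_J$. Hence
$$E\le27\Big(\frac{4\omega+5E}h+\frac{2E}h+4a_J\Big)=\frac{27(8\omega+7E)}h .$$
Since $h\ge378$, we get $E\le432\,\omega/h$.

By (e), $N(W_J)\le E/a_{J-1}\le432\mu$. So the algorithm tries the image of the tokens of $W_J$. By (a) and (b), it finds a solution of net value at least
$$\rho(W_J)-w(W_J)\ge\rho(W)-w(W)-2E\ge\rho(W)-w(W)-\eta\omega.\qquad∎$$

## 7. Proof of Theorem 1

We repeatedly compute a convex combination of two trees that meets the quota, and buy a small fraction of it. The analysis deletes the same fraction of an Euler tour of the optimum.

We prove the ratio $7/4+O(\varepsilon)$ for rational $\varepsilon\le1/10$. Set
$$R=\Big\lceil\frac2\varepsilon\ln\frac1\varepsilon\Big\rceil,\qquad\eta=\frac\varepsilon R,\qquad\zeta=\frac{\varepsilon\eta}{14(R+1)} .$$

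### 7.1 Setup

Let $T^*$ be an optimal tree, of cost $\mathrm{OPT}$. The case $\mathrm{OPT}=0$ is trivial. Guess $L\in[\mathrm{OPT},2\,\mathrm{OPT}]$. Delete edges longer than $L$. Subdivide the others into edges of length at most $\zeta L/2$, using new vertices of weight zero.

Fix an Euler tour of $T^*$ from $r$, traversing each edge once in each direction. Mark $O(1/\zeta)$ positions on it, including its ends, so that consecutive marks are at most $\zeta L$ apart along the tour. Guess the set $X$ of marked vertices. Delete all vertices farther than $\zeta L$ from $X$. The tree $T^*$ survives.

The algorithm buys small subtrees, called *pieces*, and joins them up only at the end. Let $Y$ consist of $r$ and the vertices of the pieces bought so far. In $G/Y$, the root is the contracted set $Y$ and has weight $b(Y)$.

A *state* is a pair $(Y,K)$ such that:

- $K$ is a system over $Y$ made of subwalks of the Euler tour, no two sharing a step;
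- $X\subseteq Y\cup V(K)$.

Its *weight* is $b(Y\cup V(K))$. The algorithm knows $Y$, while $K$ appears only in the analysis.

Let $\Psi(K)$ be the cost of the edges used once plus $7/4$ times the cost of the edges used twice. Then $\Phi\le\Psi\le\frac76\Phi$ and $\Phi\le\frac32L$. Initially $Y=\{r\}$ and $K$ is the whole tour. This state has weight at least $k$, and $\Psi=\frac74\mathrm{OPT}$.

### 7.2 A fractional solution

**Lemma 9.** Let $(Y,K)$ have weight at least $k$. Without knowing $K$, one can compute trees $T_1,T_2$ in $G/Y$ containing the root and $X$, and numbers $\alpha_1,\alpha_2\ge0$ summing to one, such that
$$\sum_i\alpha_ib(T_i)\ge k,\qquad\sum_i\alpha_ic(T_i)\le\Phi(K)+2\eta L,\qquad c(T_1)\le\Phi(K)+\eta L .$$

*Proof.* We first build a witness in $G/Y$ that covers $V(K)$ and has $w\le\Phi(K)$.

Orient the edges used once in their direction of traversal. They form an acyclic digraph, since they lie in $T^*$. Edges used twice are used in opposite directions, so every vertex outside $Y$ has in-degree at least its out-degree. The digraph therefore decomposes into paths starting in $Y$. Use separate copies of these paths as spines.

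Every remaining vertex of $V(K)$ is connected to $Y$ or to a spine by edges used twice. Attach these vertices one at a time through such edges. This completes the witness.

For $\lambda\ge0$, give each vertex the prize $\lambda b(v)$. Give each vertex of $X$ an additional prize greater than $\lambda b(V)+3L$. Run Theorem 3 with $\omega=\frac32L$ and additive error at most $\eta L$. The output $T$ must contain $X$, and it satisfies
$$c(T)+\lambda(k-b(T))\le\Phi(K)+\eta L.\tag{4}$$

If the output for $\lambda=0$ has weight at least $k$, use it as both trees. Otherwise, note that for $\lambda=3L$, inequality (4) and integrality force $b(T)\ge k$. Bisection finds $\lambda_1<\lambda_2\le\lambda_1+\eta L/b(V)$ whose outputs satisfy $b(T_1)<k\le b(T_2)$. This needs no monotonicity.

Choose $\alpha_1,\alpha_2$ with $\sum\alpha_ib(T_i)=k$. Averaging (4) gives
$$\sum_i\alpha_ic(T_i)\le\Phi(K)+\eta L+(\lambda_2-\lambda_1)\,\alpha_2\,(b(T_2)-k)\le\Phi(K)+2\eta L .$$
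The bound on $c(T_1)$ is immediate from (4). ∎

### 7.3 Buying a fraction of a tree

**Lemma 10.** Let $(Y,K)$ be a state of weight $m$. Let $T$ be a tree in $G/Y$ containing the root and $X$, and let $p\in[0,1]$. Split $T$ into pieces by Lemma 4 with $\theta=\eta L$.

There is a set of at most $5+3p\,c(T)/(\eta L)$ pieces, of total cost at most $p\,c(T)+4\eta L$, whose purchase gives a state $(Y',K')$ with $K'\subseteq K$ and
$$\text{weight}\ge(1-p)m+p\,b(T),$$
$$\Psi(K')\le\Psi(K)-p\,\Phi(K)+2\zeta L,\qquad\Phi(K')\ge(1-2p)\Phi(K).$$
If $p=1$, then $K'$ can be taken empty.

*Proof.* Break the walks of $K$ into *segments* at every visit to $Y\cup V(T)$. This set contains $X$, so each segment has length at most $\zeta L$.

Assign each vertex of $V(T)\setminus Y$ to one piece containing it. If a segment ends at such a vertex, assign it to that vertex's piece. Any other segment ends in $Y$ or at the end of a walk, and we assign it to an arbitrary piece.

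If we buy some pieces and delete any of their segments, the remaining steps form a system over $Y'$. Moreover, every vertex of $(V(K)\cap V(T))\setminus Y$ stays covered: it ends some segment, and that segment is deleted only if the vertex is bought. In particular, $X$ stays covered.

Assign each vertex of $V(K)\setminus(Y\cup V(T))$ to one segment containing it. Define three quantities.

- The *gain* of a piece is the weight of its assigned vertices outside $V(K)$.
- The *loss* of a segment is the weight of its assigned vertices.
- The *saving* of a segment is a sum over its steps. A step on edge $e$ counts $c(e)$ if $m_e=1$, and $\frac34c(e)$ if $m_e=2$.

Total gain minus total loss is $b(T)-m$, and the total saving is $\Phi(K)$. Deleting segments of total saving $s$ lowers $\Psi$ by at least $s$ and lowers $\Phi$ by at most $\frac43s$.

For $p=1$, buy every piece and delete every segment. Otherwise, associate four numbers with each piece: the number 1, its cost, the saving of its segments, and its gain minus the loss of its segments. Consider the vectors $\xi\in[0,1]^{\text{pieces}}$ that give the same four totals as the constant vector $p$. A vertex of this polytope has at most four fractional coordinates. Take such a vertex and buy the pieces with $\xi>0$. The bounds on their number and cost follow.

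Give each segment of a bought piece that piece's value of $\xi$. Keeping total saving and total loss fixed, move these values within $[0,1]$ until at most two are fractional. Delete the segments of value one.

The deleted saving lies in $[p\Phi(K)-2\zeta L,\ p\Phi(K)]$. The bought gain minus the deleted loss is at least $p(b(T)-m)$. The remaining claims follow. ∎

### 7.4 The algorithm

A *round* computes $T_1,T_2,\alpha_1,\alpha_2$ by Lemma 9. It applies Lemma 10 to $T_1$ with a parameter $p_1$. It then applies Lemma 10, with a parameter $p_2$, to a spanning tree of the image of $T_2$ in the newly contracted graph. That tree costs no more than $T_2$ and has at least its weight.

Perform $R$ rounds with
$$p_1=\frac{\varepsilon\alpha_1}{1-\varepsilon\alpha_2},\qquad p_2=\varepsilon\alpha_2 ,$$
and then one final round with $p_1=1$ and $p_2=\alpha_2$. Finally, repeatedly join the two closest components of the bought graph by a shortest path.

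Lemma 9 gives $p_ic(T_i)\le2L$ in every round, so each purchase has at most $7/\eta$ pieces. The algorithm tries every set of at most that many pieces at each of the $2(R+1)$ purchases. It returns the cheapest feasible outcome over all choices and guesses. This takes polynomial time. We analyse the choices supplied by Lemma 10.

**The first $R$ rounds.** If a round starts with weight at least $k$, it ends with weight at least
$$(1-p_2)\big((1-p_1)k+p_1b(T_1)\big)+p_2b(T_2)=(1-\varepsilon)k+\varepsilon\sum_i\alpha_ib(T_i)\ge k .$$

Let $\Phi$ be the value at the start of the round. The round costs at most
$$p_1c(T_1)+p_2c(T_2)+8\eta L\le\frac{\varepsilon}{1-\varepsilon}\Phi+9\eta L .$$
Since $p_1\le\varepsilon\le p_1+p_2$, it lowers $\Psi$ by at least
$$p_1\Phi+p_2(1-2p_1)\Phi-4\zeta L\ge\varepsilon(1-2\varepsilon)\Phi-4\zeta L .\tag{5}$$
So these rounds together cost at most
$$\frac{\frac74\mathrm{OPT}+4R\zeta L}{(1-\varepsilon)(1-2\varepsilon)}+9R\eta L=\Big(\frac74+O(\varepsilon)\Big)\mathrm{OPT}.$$

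**The final round.** By (5) and $\Phi\ge\frac67\Psi$, each earlier round replaces $\Psi$ by at most $(1-\varepsilon/2)\Psi+4\zeta L$. After $R$ rounds, $\Phi\le\Psi=O(\varepsilon L)$. The final round therefore costs at most
$$c(T_1)+\alpha_2c(T_2)+8\eta L\le2\Phi+11\eta L=O(\varepsilon L).$$
It leaves $K$ empty and has weight at least $\sum\alpha_ib(T_i)\ge k$. Thus $X\subseteq Y$ and $b(Y)\ge k$.

**Joining the pieces.** Each piece adds at most one component to the bought graph, so at most $14(R+1)/\eta$ joins are needed.

As long as there are several components, two of them are within distance $\zeta L$. Indeed, if $X$ meets several components, two consecutive marks lie in different ones. Otherwise one component contains $X$, and every vertex is within $\zeta L$ of it. By the choice of $\zeta$, all joins together cost at most $\varepsilon L$.

Take a spanning tree of the result and prune dangling subdivision vertices. This gives a tree of the original graph that contains $r$, has weight at least $k$, and costs at most $(7/4+O(\varepsilon))\mathrm{OPT}$. Rescaling $\varepsilon$ proves Theorem 1. ∎
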